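\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{assumption}{Assumption}

\begin{document}

\title{A bound on the number of stable minimal surfaces using Gaussian perturbations of the metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the closed stable minimal surfaces immersed in a closed orientable three-manifold whose metric is multiplied by the exponential of a Gaussian random field. For every $C^r$ metric with $10\le r<\infty$, we prove that almost surely there are at most $e^{CA}\gamma^{2\gamma}$ such surfaces of genus at most $\gamma$ and area at most $A$, and that each has first Jacobi eigenvalue at least $e^{-CA}\gamma^{-2\gamma}$. For $C^\infty$ metrics the same holds with $C$ replaced by a function of $A$ that grows as slowly as one wishes. The bumpy metrics theorem gives finiteness, but no rate.

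\citet{KM12} showed that a closed hyperbolic three-manifold has between $(c_1\gamma)^{2\gamma}$ and $(c_2\gamma)^{2\gamma}$ conjugacy classes of surface subgroups of genus at most $\gamma$. Our bound extends this law, for almost every negatively curved $C^r$ metric, from homotopy classes to the stable minimal surfaces themselves. In particular, the factor $\gamma^{2\gamma}$ is optimal.
\end{abstract}

\noindent\textbf{Keywords:} Stable minimal surfaces, bumpy metrics, Gaussian random field, prevalence, surface subgroups.

\section{Introduction}

Counting closed minimal surfaces is a basic problem in Riemannian geometry. For closed geodesics in negative curvature, the corresponding problem reduces to topology, because each nontrivial free homotopy class contains exactly one geodesic. No such reduction is available for surfaces. A single homotopy class can contain many stable minimal surfaces, even in constant curvature (\citealp{Anderson83} and \citealp{HW15}; see also the survey of \citealp{Labourie22}), and a stable surface need not be injective on fundamental groups. The known asymptotic counts therefore concern classes. Improving on \citet{Masters05}, \citet{KM12} proved that the number of conjugacy classes of surface subgroups of genus at most $\gamma$ in a closed hyperbolic three-manifold lies between $(c_1\gamma)^{2\gamma}$ and $(c_2\gamma)^{2\gamma}$. \citet{CMN22} counted nearly Fuchsian classes according to their least area.

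For the surfaces themselves, the available upper bounds are qualitative. Some genericity is needed, since a flat three-torus contains a continuum of stable tori. The bumpy metrics theorem (\citealp{White91,White17}) and the curvature estimate of \citet{Schoen83} imply that a Baire generic metric has finitely many stable surfaces below any given area. Finiteness theorems for embedded surfaces of bounded index appear in \citet{Sharp17}, \citet{Carlotto17} and \citet{CKM17}. These results are proved by compactness. To our knowledge, no growth rate in the area or the genus has been obtained for a typical metric.

The analogous question for periodic orbits is well studied. \citet{AM65} proved an exponential bound for a dense set of maps, and \citet{Kaloshin00} showed that no rate holds generically in the sense of Baire. For typical systems in the sense of measure, \citet{KH07} gave the bound $\exp(Cn^{1+\delta})$ for points of period $n$, and \citet{CG22} gave the bound $\exp(CT^{\Omega})$, with some $\Omega>1$, for closed geodesics of length at most $T$. These last two proofs use a finite-dimensional phase space and an induction on the period. Two further difficulties arise for surfaces. The number of small Jacobi eigenvalues is not bounded by the dimension. Also, different sheets of a surface can be arbitrarily close or can coincide, so the metric cannot be changed near one sheet alone.

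We state the problem here and give precise definitions in Section \ref{sec:cover}. Let $g_0$ be any metric on a closed three-manifold, let $u$ be a Gaussian random field, and put $g=e^ug_0$. Consider the count
\[
N_g(\gamma,A)=\#\{\text{closed stable minimal surfaces of $g$ with genus $\le\gamma$ and area $\le A$}\}.
\]
We ask how fast it grows, and how close to zero the first Jacobi eigenvalue $\lambda_1$ of these surfaces can be.

In this article, we prove that for $C^r$ metrics with $10\le r<\infty$ and a suitable Mat\'ern field $u$, almost surely
\begin{equation}\label{eq:main}
N_g(\gamma,A)\le e^{CA}\gamma^{2\gamma}\qquad\text{and}\qquad \lambda_1\ge e^{-CA}\gamma^{-2\gamma}
\end{equation}
for all $\gamma$ and $A$. Theorem \ref{thm:as} gives the full statement, including the $C^\infty$ case. The count is optimal up to the value of $C$ in negative curvature, where it matches the Kahn--Markovi\'c law. It is also optimal for tori, where it gives exponential growth.

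Both inequalities come from one bound on the expected number of stable surfaces with $\lambda_1\le\eps$. As in \citet{Yomdin85} and \citet{KH07}, we cover the set of solutions by small pieces and perturb on each piece. The first difficulty is handled by a lower bound on the product of the small eigenvalues. The second is handled by perturbing with a smoothed Newtonian potential, which moves the second variation in the same direction on all sheets. No induction over covers is needed.

The paper is organized as follows. Section \ref{sec:cover} contains the setup and the covering estimates. In Section \ref{sec:expected}, we bound the expected number of stable surfaces under a general Gaussian perturbation. Explicit fields and almost sure bounds are given in Section \ref{sec:explicit}, and they are applied to examples in Section \ref{sec:examples}. Section \ref{sec:discussion} describes what remains open.

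\section{Covering estimates}\label{sec:cover}

\subsection{Setup}

Let $M$ be a closed connected orientable three-manifold. Distances and norms on $M$ refer to a fixed smooth metric and a fixed finite atlas. A \emph{stable surface} of a metric $g$ is a minimal immersion $\iota:\Sigma\to M$ of a closed connected orientable surface, taken up to reparametrization, such that
\[
Q(f)=\int_\Sigma fLf\ge0\quad\text{for all }f,\qquad L=-\Delta_\Sigma-|{\rm II}|^2-{\rm Ric}(\nu,\nu).
\]
Here $\nu$ is a unit normal and ${\rm II}$ is the second fundamental form. Covers count as separate surfaces. Let $0\le\lambda_1<\lambda_2\le\cdots$ be the eigenvalues of $L$, and let $\varphi>0$ be the first eigenfunction, normalized by $\max\varphi=1$.

For positive integers $\gamma$ and $A$, let $N_g(\gamma,A)$ be the number of stable surfaces with genus at most $\gamma$ and area at most $A$. Let $N_g(\gamma,A,\eps)$ be the number of these with $\lambda_1\le\eps$. Sections \ref{sec:cover} and \ref{sec:expected} use the following assumption.

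\begin{assumption}\label{as:metric}
The metric $g_0$ is of class $C^{10}$, a number $K\ge1$ is fixed, and all metrics belong to
\[
\cG=\{e^ug_0:\ \|u\|_{C^{10}}\le K\}.
\]
\end{assumption}

The positive constants $C$ and $c$ depend only on $M$, $g_0$ and $K$, and may change from line to line. They never depend on $\gamma$, $A$, $\eps$ or the surface.

By \citet{Schoen83}, every stable surface of a metric in $\cG$ satisfies $|{\rm II}|\le C$. By Schauder estimates, each of its points has a neighborhood of fixed size that is a graph with $C^{10}$ norm at most $C$. We define the $C^k$ and H\"older norms on $\Sigma$ as suprema over these charts. A surface of area at most $A$ is covered by $CA$ charts with bounded overlap. Hence the Harnack, Schauder, Sobolev, interpolation and local Poincar\'e inequalities hold on $\Sigma$ with uniform constants. Moreover,
\begin{equation}\label{eq:basic}
{\rm genus}(\Sigma)\le CA,\qquad \lambda_1\le C,\qquad \|f\|_{H^1}^2\le Q(f)+C\|f\|_{L^2}^2,
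\end{equation}
where the first bound is the Gauss--Bonnet theorem.

\subsection{Graph representation}

Let $\Sigma$ be a stable surface of $g\in\cG$ with area at most $A$. The map $X(x,y)=\exp_{\iota(x)}(y\nu(x))$ is a local diffeomorphism on $\Sigma\times(-c,c)$ with uniform $C^9$ bounds. The \emph{graph} of a function $w$ with small $C^1$ norm is the immersion $x\mapsto X(x,w(x))$. Its area in a metric $g'\in\cG$ is
\[
\cA_{g'}(w)=\int_\Sigma J_{g'}(x,w,\nabla w),
\]
where $J_{g'}$ is bounded in $C^8$. Differentiating under the integral gives
\begin{align}
|(D\cA_{g'}(w)-D\cA_{g''}(w))[z]|&\le C\sqrt A\,\|g'-g''\|_{C^2}\|z\|_{H^1},\label{eq:lip1}\\
|(D^2\cA_{g'}(w)-D^2\cA_{g''}(w'))[z,z]|&\le C\big(\|w-w'\|_{C^1}+\|g'-g''\|_{C^2}\big)\|z\|_{H^1}^2.\label{eq:lip2}
\end{align}
Suppose that $\|w\|_{C^3}\le c$ and that the graph of $w$ is minimal for $g'$, with second variation $Q'$. Then
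\begin{equation}\label{eq:beta}
D^2\cA_{g'}(w)[z,z]=Q'(\beta z),
\end{equation}
where $\beta$ is the normal component of $\partial_yX$ along the graph. Both $\beta$ and $1/\beta$ are bounded in $C^1$.

The next lemma says that stable surfaces that are uniformly close are graphs over each other.

\begin{lemma}\label{lem:graph}
Let $\iota:\Sigma\to M$ and $\iota':\Sigma'\to M$ be stable surfaces of two metrics in $\cG$. Suppose that a homeomorphism $\Psi:\Sigma'\to\Sigma$ satisfies $\dist(\iota\circ\Psi,\iota')\le\eta\le c$ everywhere. Then $\Sigma'$ is the graph over $\Sigma$ of a function $w$ with $\|w\|_{C^3}\le C\eta^{1/4}$.
\end{lemma}

\begin{proof}
For $x\in\Sigma$, let $X_x^{-1}$ be the inverse branch of $X$ on the ball $B(\iota(x),c)$ that sends $\iota(x)$ to $(x,0)$. The branches for nearby points $x$ agree where both are defined. Hence
\[
(\pi(x'),y(x'))=X^{-1}_{\Psi(x')}(\iota'(x'))
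\]
defines an immersion of $\Sigma'$ into $\Sigma\times\R$ with uniform $C^4$ bounds. We have $|y|\le C\eta$ and $\dist(\pi,\Psi)\le C\eta$. By interpolation, $|\nabla y|\le C\sqrt\eta$. So $d\pi$ is invertible with bounded inverse, and $\pi$ is a covering map. It is homotopic to $\Psi$, so it has degree $\pm1$ and is a diffeomorphism. The function $w=y\circ\pi^{-1}$ satisfies $|w|\le C\eta$ and $\|w\|_{C^4}\le C$, and interpolation gives the result.
\end{proof}

\subsection{Coarse classes}

We first count stable surfaces up to a fixed accuracy. The argument adapts the count of labeled triangulations in \citet{Masters05} and \citet{KM12}.

\begin{lemma}\label{lem:coarse}
Fix a small $\zeta>0$. The pairs $(g,\Sigma)$, with $g\in\cG$ and $\Sigma$ a stable surface of $g$ of genus at most $\gamma$ and area at most $A$, can be divided into at most $e^{C_\zeta A}\gamma^{2\gamma}$ classes with the following property. In each class, every surface is the graph over every other surface of a function with $C^3$ norm at most $\zeta$.
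\end{lemma}

\begin{proof}
Fix a small $\eta>0$. Since its geometry is uniformly bounded, $\Sigma$ has a triangulation with $n\le C_\eta A$ edges whose triangles have diameter at most $\eta$. One can take the Delaunay triangulation of a net in general position (\citealp{BDG18}). Label each triangle by a point of a fixed $\eta$-net of $M$ that lies within $\eta$ of its image. If two surfaces have isomorphic labeled triangulations, the isomorphism gives a homeomorphism $\Psi$ with $\dist(\iota\circ\Psi,\iota')\le C\eta$. So Lemma \ref{lem:graph} gives the required property when $\eta$ is small in terms of $\zeta$. A triangulation has at most $C_\eta^n$ labelings, and it remains to count triangulations.

Let the genus be $\gamma'\le\gamma$. Choose a spanning tree $T$, and a spanning tree $T^*$ of the dual graph that crosses no edge of $T$. By Euler's formula, $2\gamma'$ edges are neither in $T$ nor crossed by $T^*$. Call them the extra edges. A walk around $T$ passes each edge of $T$ twice and meets both ends of every other edge. Record whether each of these $2n$ events is a first passage, a second passage, an end of an extra edge, or an end of an edge crossed by $T^*$. There are at most $4^{2n}$ such words, and the word determines the plane tree $T$ with all the ends attached.

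The ends of the extra edges can be paired in at most $(4\gamma')^{2\gamma'}\le4^n\gamma^{2\gamma}$ ways. Cutting along $T$ and the extra edges leaves a disc. The remaining edges are disjoint chords of this disc, so their ends can be paired in at most $4^n$ ways. Thus there are at most $4^{4n}\gamma^{2\gamma}$ triangulations with $n$ edges, and we sum over $n\le C_\eta A$.
\end{proof}

\subsection{Small eigenvalues}

Apart from $\lambda_1$, the small eigenvalues of a stable surface have a product that is at least exponential in the area. The proof uses a spanning tree, as in the matrix-tree theorem. A related bound for graphs, on the number of eigenvalues near the extreme one, appears in \citet{JTYZZ21}. We write $\log_+x=\max(\log x,0)$.

\begin{lemma}\label{lem:det}
There is $c_0>0$ such that every stable surface of area at most $A$ satisfies
\[
\sum_{i\ge2}\log_+(c_0/\lambda_i)\le CA .
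\]
In particular, $\lambda_2\ge e^{-CA}$, and $Q(f)\ge e^{-CA}\|f\|_{H^1}^2$ whenever $\int f\varphi=0$.
\end{lemma}

\begin{proof}
Fix a small $r_0>0$ and a maximal $r_0$-separated set $x_1,\dots,x_n$ in $\Sigma$, so that $n\le CA$. Let $V_i$ be the Voronoi cell of $x_i$. It lies between the balls of radii $r_0/2$ and $r_0$ about $x_i$. Since $\Sigma$ is connected, we can number the points so that for each $i\ge2$ there is $j(i)<i$ with $x_{j(i)}$ within $2r_0$ of $x_i$.

For a function $\psi=\varphi f$, put
\[
m_i=\|\varphi\|_{L^2(V_i)},\qquad f_i=m_i^{-2}\int_{V_i}\varphi^2f,\qquad z_i=m_if_i .
\]
The $z_i$ are the coordinates of $\psi$ along the orthonormal functions $\varphi 1_{V_i}/m_i$. The component of $\psi$ orthogonal to these functions is $\psi^\perp=\sum_i\varphi(f-f_i)1_{V_i}$. Integration by parts gives
\[
Q(\varphi f)=\lambda_1\int\varphi^2f^2+\int\varphi^2|\nabla f|^2\ge\int\varphi^2|\nabla f|^2 .
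\]
By the Harnack inequality, $\varphi$ is comparable to $m_i$ on the ball $B(x_i,3r_0)$, which contains $V_i$ and $V_{j(i)}$. Summing the Poincar\'e inequalities on these balls, we obtain
\begin{equation}\label{eq:tree}
CQ(\psi)\ge\|\psi^\perp\|_{L^2}^2+\sum_{i\ge2}m_i^2(f_i-f_{j(i)})^2 .
\end{equation}

Define an $n\times n$ matrix $U$ by $(Uz)_1=z_1$ and $(Uz)_i=z_i-(m_i/m_{j(i)})z_{j(i)}$ for $i\ge2$. On the hyperplane $z_1=0$, the right side of \eqref{eq:tree} equals $\|\psi^\perp\|_{L^2}^2+|Uz|^2$. Let $\sigma_1\le\dots\le\sigma_n$ be the singular values of $U$. By the min-max principle, $C\lambda_{i+1}\ge\min(\sigma_i^2,1)$ for $i\le n$, and $C\lambda_{i+1}\ge1$ for $i>n$.

The matrix $U$ is triangular with unit diagonal, so $\prod_i\sigma_i=1$. Its entries are bounded, and each row and column has boundedly many nonzero entries, so $\sigma_n\le C$. Therefore
\[
\sum_i\log_+(1/\sigma_i)=\sum_i\log_+\sigma_i\le Cn ,
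\]
which proves the first claim. The other two follow from it and \eqref{eq:basic}.
\end{proof}

\subsection{Fine classes}

We now refine a coarse class down to accuracy $\rho$. Lemma \ref{lem:det} shows that the cost is $e^{CA}\rho^{-C}$, so the power of $\rho$ does not grow with the area.

\begin{prop}\label{prop:fine}
There is $\zeta>0$ such that the following holds. Let $\Sigma$ be a stable surface of area at most $A$, and let $0<\rho<1/2$. Let $\cX$ be a set of pairs $(g',w)$ such that $g'\in\cG$, $\|w\|_{C^3}\le\zeta$, and the graph of $w$ over $\Sigma$ is a stable surface of $g'$. Suppose that any two metrics in $\cX$ are within $\rho^2$ in $C^2$. Then $\cX$ can be divided into at most $e^{CA}\rho^{-C}$ parts, in each of which any two functions differ by at most $CA^{1/4}\rho^{1/2}$ everywhere.
\end{prop}

\begin{proof}
Put $\|z\|=A^{-1/2}\|z\|_{H^1}$, and measure the diameter of a subset of $\cX$ by this norm on its functions. The diameter of $\cX$ is at most $d_0=C\zeta$. The constants below do not depend on $\zeta$, so we may take $d_0$ as small as needed. In particular, the difference of two functions in $\cX$ is $1$-Lipschitz and bounded by $1$. Let $P\subset\cX$ have diameter at most $d$, where $\rho<d\le d_0$. We divide $P$ in two stages into sets of diameter at most $d/2$.

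\emph{First stage.} Put $b=d^{1/4}$, and take a maximal $b$-separated set in $\Sigma$. It has $Y\le CA/b^2$ points. Fix a function $w_0$ in $P$. For each $w$ in $P$, round the values of $z=w-w_0$ at these points to the nearest multiple of $4b$. If a rounded value is nonzero, then $|z|\ge b$ on the ball of radius $b/2$ about that point. These balls are disjoint and $\int z^2\le d^2A$, so at most $k=CdA$ rounded values are nonzero. Each has at most $C/b$ possible values. Weighting each nonzero entry by $d^2$, we see that the number of possible rounded vectors is at most
\[
d^{-2k}\,(1+Cd^2/b)^{Y}\le\exp(CA\sqrt d).
\]
Divide $P$ according to the rounded vector. In each part $P'$, the functions differ by at most $6b$ everywhere. By interpolation, they differ by at most $Cd^{1/8}$ in $C^1$.

\emph{Second stage.} Fix $(g_1,w_1)\in P'$. Let $H$ be the nonnegative self-adjoint operator on $H^1$ that represents $D^2\cA_{g_1}(w_1)$. By \eqref{eq:lip2}, there is $\theta=C_1d^{1/8}$ such that $D^2\cA_{g'}(w)$ is within $\theta$ of $H$ for every metric $g'$ in $P'$ and every $w$ in the convex hull of the functions in $P'$. Let $\Pi$ be the spectral projection of $H$ for the interval $[0,2\theta)$, and let $m$ be its rank.

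For any member $(g',w')$ of $P'$, we have $D^2\cA_{g'}(w')[z,z]\le3\theta\|z\|_{H^1}^2$ on the range of $\Pi$. By \eqref{eq:beta}, \eqref{eq:basic} and the min-max principle, the eigenvalues of that member satisfy
\begin{equation}\label{eq:rank}
m\le\#\{i:\lambda_i\le C_2d^{1/8}\}.
\end{equation}

Next take two members $(g',w')$ and $(g'',w'')$ of $P'$, and put $z=w'-w''$. We have $D\cA_{g'}(w')=0$ and $D\cA_{g''}(w'')=0$. Integrating $D^2\cA_{g'}$ from $w''$ to $w'$ and using \eqref{eq:lip1} gives $\|Hz\|\le\theta\|z\|+C\rho^2$. Since $\|z-\Pi z\|\le\|Hz\|/(2\theta)$, it follows that
\[
\|z\|\le2\|\Pi z\|+C\rho^2/\theta\le2\|\Pi z\|+d/4 .
\]
The image of $P'$ under $\Pi$ has diameter at most $d$ in a space of dimension $m$. It can be divided into at most $33^m$ sets of diameter at most $d/8$. The corresponding parts of $P'$ have diameter at most $d/2$.

\emph{Iteration.} Apply the two stages with $d_j=2^{-j}d_0$ for as long as $d_j>\rho$. This takes at most $C\log(1/\rho)$ steps and produces a finite tree of subsets of $\cX$. Follow one branch to a leaf, and let $m_j$ be the ranks met along it. Inequality \eqref{eq:rank} applies at every step to any fixed member of the leaf, whose area is at most $CA$. We may assume that $C_2d_0^{1/8}\le c_0/2$. Then Lemma \ref{lem:det} gives
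\[
\sum_jm_j\le C\log(1/\rho)+C\sum_{i\ge2}\log_+(c_0/\lambda_i)\le C\log(1/\rho)+CA .
\]
Also $\sum_j\sqrt{d_j}\le C$. So the product of the branching numbers along any branch is at most $e^{CA}\rho^{-C}$. A walk from the root that chooses each child uniformly at random reaches every leaf with probability at least the reciprocal of this bound. Hence there are at most $e^{CA}\rho^{-C}$ leaves.

Finally, the difference $z$ of two functions in a leaf is $1$-Lipschitz with $\int z^2\le\rho^2A$. This gives $\sup|z|^4\le C\rho^2A$.
\end{proof}

\section{Expected counts}\label{sec:expected}

The previous section does not limit the number of surfaces inside one fine class. In this section, we bound that number on average, first along a line of metrics and then under a Gaussian law. Throughout, we write
\[
\ell(\eps)=\eps\,(1+\log_+(1/\eps)),\qquad\eps>0 .
\]
Note that $\ell(t\eps)\le t\,\ell(\eps)$ for $t\ge1$.

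\subsection{A smoothed Newtonian potential}

A conformal factor with a nonzero second normal derivative shifts the Jacobi spectrum. This is a familiar device for a single embedded surface; see, for example, \citet{IMN18}. We need a factor that works without any information about the sheets.

For $p\in M$, take a chart of the atlas that contains a ball of fixed radius about $p$. Make an affine change to coordinates $x$ in which $p=0$ and $g_0(p)$ is the identity matrix. For $0<\delta<1$, define
\begin{equation}\label{eq:h}
h_p=\chi_p\cdot(|x|^2+\delta^2)^{-1/2}.
\end{equation}
Here $0\le\chi_p\le1$ is a cutoff supported in the chart and equal to $1$ on a ball of fixed radius about $p$. The cutoffs are chosen independently of $g_0$, and bounded in every $C^m$ uniformly in $p$.

Put $R=(\dist(\cdot,p)^2+\delta^2)^{1/2}$. The Euclidean Laplacian of $(|x|^2+\delta^2)^{-1/2}$ is $-3\delta^2(|x|^2+\delta^2)^{-5/2}$, and every $g\in\cG$ is a multiple of the identity at $x=0$. Hence
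\begin{equation}\label{eq:hbounds}
|\nabla^mh_p|\le C_mR^{-1-m},\qquad \Delta_gh_p\le-c\,\delta^2R^{-5}+CR^{-2}.
\end{equation}
On a stable surface of area at most $A$, summing over $CA$ charts gives $\int_\Sigma R^{-m}\le C_mA\delta^{2-m}$ for real $m>2$. In particular,
\begin{equation}\label{eq:R}
\begin{gathered}
\|R^{-2}\|_{L^1}+\|R^{-2}\|_{L^{8/7}}\le CA\delta^{-1/4},\qquad \|R^{-3}\|_{L^{8/7}}\le CA\delta^{-5/4},\\
\|R^{-3}\|_{L^1}+\|R^{-2}\|_{L^2}\le CA\delta^{-1}.
\end{gathered}
\end{equation}
We say that a stable surface is \emph{pinned at $p$} if $\varphi$ attains its maximum at a point whose image is within $\delta$ of $p$.

\subsection{Local count}

We need the following lemma about the zeros of a function near a saddle. It rests on the area formula, as does the Kac--Rice formula (\citealp{AW09}).

\begin{lemma}\label{lem:plane}
Let $f(s,\tau)$ be a $C^2$ function on an open square of side at most $1$. Suppose that its Hessian is everywhere within $1/2$, in operator norm, of $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Then
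\[
\int\#\{s:\ f(s,\tau)=0,\ |f_s(s,\tau)|\le\eps\}\,d\tau\le C\ell(\eps).
\]
\end{lemma}

\begin{proof}
The hypothesis gives $|\nabla f(z)-\nabla f(z')|\ge|z-z'|/2$. So $f$ has at most one critical point, which does not affect the integral. The rest of the zero set is a $C^1$ curve $\Gamma$.

On each line parallel to a diagonal, $f$ is strictly convex or strictly concave. So such a line meets $\Gamma$ at most twice. Projecting in the two diagonal directions shows that a Borel subset of $\Gamma$ of diameter $d$ has length at most $4d$. Hence the part of $\Gamma$ where $|\nabla f|\le a$ has length at most $C\min(a,1)$.

Along $\Gamma$ we have $|d\tau|=|f_s|\,|\nabla f|^{-1}dl$, where $dl$ is arc length. By the area formula, the integral in the lemma is at most
\[
\int_\Gamma\min\Big(1,\frac{\eps}{|\nabla f|}\Big)dl\le\int_0^1{\rm length}\big(\Gamma\cap\{|\nabla f|\le\eps/y\}\big)\,dy\le C\int_0^1\min(1,\eps/y)\,dy\le C\ell(\eps).\qedhere
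\]
\end{proof}

The next proposition is the main estimate. It allows $\Sigma$ to be degenerate, to be a cover, and to have any number of sheets near $p$.

\begin{prop}\label{prop:local}
There are constants $\kappa,\kappa'>0$ such that the following holds with $\delta=e^{-\kappa A}$. Let $\Sigma$ be a stable surface of $g\in\cG$ that has area at most $A$ and is pinned at $p$. Put $g_t=e^{th_p}g$. For $|t|\le e^{-\kappa'A}$ with $g_t\in\cG$, let $n(t)$ be the number of functions $w$ with $\|w\|_{C^3}\le e^{-\kappa'A}$ whose graph is a stable surface of $g_t$ with $\lambda_1\le\eps$. Put $n(t)=0$ for all other $t$. Then
\[
\int n(t)\,dt\le e^{CA}\ell(\eps).
\]
\end{prop}

\begin{proof}
Write $h=h_p$. In this proof, $B$ stands for a quantity $e^{CA}$ in which $C$ does not depend on $\kappa$, and $B'$ for one in which $C$ may depend on $\kappa$. Both may change from line to line. By Schauder estimates, $\|\varphi\|_{C^{2,1/2}}\le C$, and so $\|\varphi\|_{L^2}\ge c$.

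\emph{Step 1: reduction to one variable.} The area of a graph in the metric $g_t$ is
\[
\cA(w,t)=\int_\Sigma e^{th(X(x,w))}J_g(x,w,\nabla w).
\]
Let $\cM(w,t)$ be its $L^2$ gradient in $w$. It is affine in $\nabla^2w$, with coefficients of class $C^6$ in $(x,w,\nabla w)$. So $\cM$ is a $C^3$ map from a ball of radius $1/B'$ in $C^{2,1/2}\times\R$ to $C^{1/2}$, with derivatives bounded by $B'$. At the origin,
\[
\cM=0,\qquad D_w\cM=L,\qquad\partial_t\cM=\partial_\nu h .
\]

Let $P$ be the $L^2$ projection onto $\varphi^\perp$, and put $V=C^{2,1/2}\cap\varphi^\perp$. By Lemma \ref{lem:det} and Schauder estimates, $L:V\to C^{1/2}\cap\varphi^\perp$ has an inverse of norm at most $B$. We apply the implicit function theorem with these bounds. For $|s|,|t|\le1/B'$, the equation
\[
P\cM(s\varphi+v,t)=0
\]
has a solution $v(s,t)\in V$ with $v(0,0)=0$. It is the only solution in a ball of radius $1/B'$, and it is of class $C^3$ with derivatives bounded by $B'$. Put
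\[
W=s\varphi+v(s,t),\qquad F(s,t)=\cA(W,t),\qquad E=F_s=\int_\Sigma\cM(W,t)\,\varphi .
\]
Then $E$ is of class $C^3$ with derivatives bounded by $B'$. The minimal graphs of $g_t$ near $w=0$ are exactly the functions $W(s,t)$ with $E(s,t)=0$.

Let $Z=(W,t)$, and let $i,j,k\in\{s,t\}$ denote partial derivatives. By construction, $D\cA(Z)$ vanishes on $V\times\{0\}$. Differentiating this fact shows that $D^2\cA(Z)[Z_i,\cdot]$ also vanishes there. Since $Z_{ij}\in V\times\{0\}$, we obtain
\begin{equation}\label{eq:chain}
F_{ij}=D^2\cA(Z)[Z_i,Z_j],\qquad F_{ijk}=D^3\cA(Z)[Z_i,Z_j,Z_k].
\end{equation}

\emph{Step 2: the Hessian of $E$ at the origin.} At the origin, $W_s=\varphi$. The function $\psi=W_t$ lies in $V$ and solves $L\psi=-P\partial_\nu h$. By Lemma \ref{lem:det}, H\"older's inequality and the Sobolev inequality,
\[
\|\psi\|_{H^1}^2\le B\,Q(\psi)=-B\int\psi\,\partial_\nu h\le B\|R^{-2}\|_{L^{8/7}}\|\psi\|_{H^1}.
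\]
So \eqref{eq:R} gives
\begin{equation}\label{eq:psi}
\|\psi\|_{L^8}+\|\psi\|_{H^1}\le B\delta^{-1/4}.
\end{equation}
Let $G_m(w)=\int h(X(x,w))^mJ_g(x,w,\nabla w)$. By \eqref{eq:chain}, at the origin
\begin{align*}
E_{ss}&=D^3\cA_g[\varphi,\varphi,\varphi],\\
E_{st}&=D^3\cA_g[\varphi,\varphi,\psi]+D^2G_1[\varphi,\varphi],\\
E_{tt}&=D^3\cA_g[\varphi,\psi,\psi]+2D^2G_1[\varphi,\psi]+DG_2[\varphi].
\end{align*}
The three terms involving $D^3\cA_g$ are bounded by $B$, $B\delta^{-1/4}$ and $B\delta^{-1/2}$, respectively. By \eqref{eq:hbounds}, \eqref{eq:R} and \eqref{eq:psi},
\[
|D^2G_1[\varphi,\psi]|+|DG_2[\varphi]|\le C\int_\Sigma\big(R^{-3}|\psi|+R^{-2}|\nabla\psi|+R^{-3}\big)\le B\delta^{-3/2}.
\]

It remains to estimate $D^2G_1[\varphi,\varphi]$. The curves $y\mapsto X(x,y)$ are geodesics normal to $\Sigma$, and the first variation of the area element vanishes pointwise because $\Sigma$ is minimal. Hence
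\[
D^2G_1[\varphi,\varphi]=\int_\Sigma\varphi^2\Hess h(\nu,\nu)+O\Big(\int_\Sigma h\Big).
\]
Minimality also gives $\Hess h(\nu,\nu)=\Delta_gh-\Delta_\Sigma h$. Moreover, $\int\varphi^2\Delta_\Sigma h=\int h\,\Delta_\Sigma(\varphi^2)=O(\int h)$. So by \eqref{eq:hbounds} and \eqref{eq:R},
\[
D^2G_1[\varphi,\varphi]\le-c\int_\Sigma\varphi^2\delta^2R^{-5}+B\delta^{-1/4}.
\]
The integrand on the right is nonnegative on every sheet. Since $\Sigma$ is pinned at $p$, there is an intrinsic disc of radius $\delta$ on which $\varphi\ge1/2$ and $R\le C\delta$, provided that $\kappa$ is large. This disc contributes at least $c\delta^{-1}$ to the integral. Altogether, for large $\kappa$,
\begin{equation}\label{eq:hess}
|E_{ss}|\le B,\qquad E_{st}\le-c\delta^{-1},\qquad|E_{tt}|\le B\delta^{-3/2}\qquad\text{at the origin}.
\end{equation}

\emph{Step 3: counting.} Define
\[
f(s,\tau)=\frac{E(s,\delta^{3/4}\tau)}{\delta^{3/4}E_{st}(0,0)} .
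\]
By \eqref{eq:hess}, at the origin $f_{s\tau}=1$ and $|f_{ss}|+|f_{\tau\tau}|\le B\delta^{1/4}$. We now fix $\kappa$ so large that $B\delta^{1/4}\le1/4$ for all $A\ge1$, and that the denominator of $f$ has absolute value at least $1$. The third derivatives of $f$ are bounded by $B'$. So Lemma \ref{lem:plane} applies on a square of side $1/B'$ centered at the origin.

By Lemma \ref{lem:det} and \eqref{eq:lip2}, we can shrink this square so that the form $H=D_w^2\cA(W,t)$ satisfies $H[z',z']\ge\|z'\|_{H^1}^2/B'$ for all $z'\in V$. Take $\kappa'$ so large that every pair $(t,w)$ counted by $n(t)$ has the form $(t,W(s,t))$ with $(s,\delta^{-3/4}t)$ in the square.

For such a pair, $E=0$. By Step 1, $W_s$ is $H$-orthogonal to $V$ and $H[W_s,W_s]=E_s$. Stability gives $E_s\ge0$. Every $z\in C^{2,1/2}$ can be written as $z=aW_s+z'$ with $z'\in V$. Since $E_s\le B'$ and $\|W_s\|_{L^2}\le B'$,
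\[
H[z,z]=a^2E_s+H[z',z']\ge E_s\|z\|_{L^2}^2/B' .
\]
By \eqref{eq:beta}, this gives $|f_s|\le E_s\le B'\lambda_1\le B'\eps$. Since $dt=\delta^{3/4}d\tau$, Lemma \ref{lem:plane} yields
\[
\int n(t)\,dt\le C\ell(B'\eps)\le B'\ell(\eps).
\]
As $\kappa$ is now fixed, this is the stated bound.
\end{proof}

From here on, $\delta=e^{-\kappa A}$ in the definition of $h_p$ and of pinned surfaces.

\subsection{General bound under Gaussian perturbations}

\begin{assumption}\label{as:gauss}
The field $u$ is a centered Gaussian random element of $C^{10}(M)$, and its Cameron--Martin space $\cH$ contains all the functions $h_p$.
\end{assumption}

\begin{thm}\label{thm:expected}
Under Assumptions \ref{as:metric} and \ref{as:gauss}, for all $\gamma$, $A$ and $\eps>0$,
\[
\E\Big[N_{e^ug_0}(\gamma,A,\eps)\,1_{\{\|u\|_{C^{10}}\le K\}}\Big]\le e^{CA}\,\gamma^{2\gamma}\,\ell(\eps)\,\sup_{p\in M}\|h_p\|_{\cH}.
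\]
\end{thm}

\begin{proof}
For $\|u\|_{C^{10}}\le K$, let $N^p(u)$ be the number of surfaces counted by $N_{e^ug_0}(\gamma,A,\eps)$ that are pinned at $p$. Put $N^p(u)=0$ for all other $u$.

These counts are Borel functions of $u$. Indeed, define the distance between two surfaces as $\inf_\Psi\sup\dist(\iota\circ\Psi,\iota')$, over homeomorphisms $\Psi$. By Lemma \ref{lem:graph}, it is positive for distinct surfaces. By the Arzel\`a--Ascoli theorem, the set of $u$ with $k$ counted surfaces at mutual distances at least $1/j$ is closed.

Fix $p$ and $v\in C^{10}(M)$. We first show that
\begin{equation}\label{eq:line}
\int_\R N^p(v+th_p)\,dt\le e^{CA}\gamma^{2\gamma}\ell(\eps).
\end{equation}
Since $h_p(p)=1/\delta$, the values of $t$ with $\|v+th_p\|_{C^{10}}\le K$ form an interval of length at most $2K$. Put $\rho=e^{-\kappa''A}$, with a large constant $\kappa''$. Cut the interval into at most $e^{CA}$ subintervals of length at most $\rho$, on each of which the metrics $e^{v+th_p}g_0$ are within $\rho^2$ of each other in $C^2$.

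Consider the pairs $(t,\Sigma)$ counted in \eqref{eq:line}. Divide them according to the subinterval, and then according to the class of Lemma \ref{lem:coarse}, with the $\zeta$ of Proposition \ref{prop:fine}. Write the members of each resulting set as graphs over one of them, and divide again by Proposition \ref{prop:fine}. This gives at most $e^{CA}\gamma^{2\gamma}$ parts.

In each part, choose a pair $(t_0,\Sigma_0)$. By Lemma \ref{lem:graph}, every surface in that part is a graph over $\Sigma_0$ with $C^3$ norm at most $C(A^{1/4}\rho^{1/2})^{1/4}$. For large $\kappa''$, this quantity and $\rho$ are both at most $e^{-\kappa'A}$. So Proposition \ref{prop:local}, applied to $\Sigma_0$, bounds the contribution of the part by $e^{CA}\ell(\eps)$. This proves \eqref{eq:line}.

Since $h_p\in\cH$, we can write $u=v+Th_p$, where $T$ is a centered Gaussian variable of variance $\|h_p\|_\cH^{-2}$ and $v$ is independent of $T$. The density of $T$ is at most $\|h_p\|_\cH$. Conditioning on $v$ and using \eqref{eq:line},
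\[
\E[N^p(u)]\le e^{CA}\gamma^{2\gamma}\ell(\eps)\,\|h_p\|_\cH .
\]
Finally, $M$ has a $\delta$-net with at most $C\delta^{-3}\le e^{CA}$ points, and every stable surface is pinned at one of them. Summing over the net completes the proof.
\end{proof}

\section{Explicit bounds}\label{sec:explicit}

Theorem \ref{thm:expected} involves the field only through the norms $\|h_p\|_\cH$. In this section, we construct fields for which these norms are small enough, and deduce bounds that hold for all $\gamma$ and $A$ at once.

\subsection{Choice of the field}

Let $e_j$ be an orthonormal basis of Laplace eigenfunctions for the fixed smooth metric, with eigenvalues $\mu_j\ge0$. For $h=\sum h_je_j$, write $\|h\|_m^2=\sum(1+\mu_j)^mh_j^2$ for the Sobolev norm. We consider fields
\begin{equation}\label{eq:field}
u=\sum_j\xi_je_j/b_j,\qquad\text{for which}\qquad\|h\|_\cH^2=\sum_jb_j^2h_j^2,
\end{equation}
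where the $\xi_j$ are independent standard Gaussian variables and $b_j>0$.

\begin{lemma}\label{lem:field}
Let $10\le r\le\infty$. If $r<\infty$, put $\omega=0$. If $r=\infty$, let $\omega(A)\ge0$ be any sequence tending to infinity. There is a field of the form \eqref{eq:field} with paths in $C^r(M)$, depending only on $M$, $r$ and $\omega$, such that for every $g_0$ and $K$,
\[
\sup_p\|h_p\|_\cH\le e^{(C+\omega(A)/2)A}\qquad\text{for all }A,
\]
where $C$ may also depend on $r$ and $\omega$.
\end{lemma}

\begin{proof}
By \eqref{eq:h}, there are constants $C(m,k)$, increasing in $k$, such that $\|h_p\|_m\le C(m,k)\,\delta^{-1-m}$ whenever the eigenvalues of $g_0$ in the fixed atlas lie in $[1/k,k]$.

For $r<\infty$, take the Mat\'ern weights $b_j=(1+\mu_j)^{(r+4)/2}$. By Weyl's law, $\E\|u\|_{r+2}^2=\sum(1+\mu_j)^{-2}<\infty$. So $u\in C^r(M)$ almost surely. Also $\|h_p\|_\cH=\|h_p\|_{r+4}\le e^{CA}$.

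For $r=\infty$, choose numbers $0<a_m\le1/m!$ so small that
\[
a_m\,C(m,m)\,e^{m(m+1)A}\le2^{-m}e^{A\omega(A)/2}\qquad\text{for all }m,A\ge1 .
\]
This is possible because $\omega$ tends to infinity. Put $b_j^2=\sum_{m\ge1}a_m^2(1+\mu_j)^m$. Then $b_j\ge a_m(1+\mu_j)^{m/2}$ for every $m$, so $u\in C^\infty(M)$ almost surely. Moreover,
\[
\|h_p\|_\cH\le\sum_{m\ge1}a_m\|h_p\|_m\le\sum_{m\ge1}a_m\,C(m,k)\,e^{\kappa(m+1)A}.
\]
The terms with $m\ge\max(k,\kappa)$ add up to at most $e^{A\omega(A)/2}$. The other terms, finite in number, add up to at most $e^{CA}$.
\end{proof}

\subsection{Almost sure bounds}

\begin{thm}\label{thm:as}
Let $r$, $\omega$ and $u$ be as in Lemma \ref{lem:field}. Let $g_0$ be any $C^r$ metric on $M$, and let $\sigma>0$. Almost surely, the metric $g=e^{\sigma u}g_0$ has the following property. There is a constant $C_g$ such that, for all positive integers $\gamma$ and $A$,
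\[
N_g(\gamma,A)\le e^{(C_g+\omega(A))A}\,\gamma^{2\gamma},
\]
and every stable surface of genus at most $\gamma$ and area at most $A$ satisfies
\[
\lambda_1\ge e^{-(C_g+\omega(A))A}\,\gamma^{-2\gamma}.
\]
\end{thm}

\begin{proof}
It is enough to work on the event $\Omega=\{\|\sigma u\|_{C^{10}}\le K\}$ for each integer $K$. The Cameron--Martin norm of $\sigma u$ is $\|\cdot\|_\cH/\sigma$. By Theorem \ref{thm:expected} and Lemma \ref{lem:field},
\begin{equation}\label{eq:exp}
\E[N_g(\gamma,A,\eps)1_\Omega]\le\Lambda\,\gamma^{2\gamma}\ell(\eps),\qquad\Lambda=e^{(C+\omega(A)/2)A}\ge e^A,
\end{equation}
where $C$ may now depend on $\sigma$. By \eqref{eq:basic}, we need only consider $\gamma\le CA$, and $N_g(\gamma,A)=N_g(\gamma,A,\eps)$ for a large constant $\eps$. So almost surely on $\Omega$, every $N_g(\gamma,A)$ is finite. Letting $\eps\to0$ in \eqref{eq:exp} shows that almost surely on $\Omega$, every stable surface has $\lambda_1>0$.

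By Markov's inequality, the probability that $\Omega$ occurs and $N_g(\gamma,A)>e^A\Lambda\gamma^{2\gamma}$ is at most $Ce^{-A}$. Next take $\eps=\Lambda^{-2}\gamma^{-2\gamma}$. The probability that $\Omega$ occurs and $N_g(\gamma,A,\eps)\ge1$ is at most the expectation in \eqref{eq:exp}, which is at most
\[
\Lambda^{-1}(1+2\log\Lambda+2\gamma\log\gamma).
\]
Both bounds are summable over the pairs $(\gamma,A)$ with $\gamma\le CA$. By the Borel--Cantelli lemma, only finitely many of these events occur. The exceptional pairs involve finitely many surfaces, each with $\lambda_1>0$, and they are absorbed by increasing $C_g$.
\end{proof}

For finite $r$, this is \eqref{eq:main}. The field does not depend on $g_0$, and adding a fixed function to $\sigma u$ only changes $g_0$. So in every conformal class, the conformal factors that satisfy the conclusion form a prevalent subset of $C^r(M)$ in the sense of \citet{HSY92}. In particular, such metrics are dense.

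\section{Examples}\label{sec:examples}

We now compare Theorem \ref{thm:as} with lower bounds that hold for every metric. These use the following classical result. If a map from a closed orientable surface of positive genus into $M$ is injective on fundamental groups, then there is a map of least area among those that induce the same subgroup up to conjugacy (\citealp{SY79} and \citealp{SU82}), and this map is an immersion (\citealp{Osserman70} and \citealp{Gulliver73}). It is therefore a stable surface. Non-conjugate subgroups give different surfaces.

In this section, $g$ is a metric that satisfies the conclusion of Theorem \ref{thm:as}, and the constants depend on $g$. When $r=\infty$, we take $\omega(A)=\sqrt{\log A}$.

\subsection{Negative curvature}

\begin{cor}\label{cor:neg}
Suppose that $M$ admits a hyperbolic metric and that $g$ has negative sectional curvature. Let $N_g(\gamma)$ be the number of stable surfaces of genus at most $\gamma$, with no restriction on the area. If $r<\infty$, then
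\[
(c\gamma)^{2\gamma}\le N_g(\gamma)\le(C\gamma)^{2\gamma}\qquad\text{for all large }\gamma .
\]
If $r=\infty$, then $\log N_g(\gamma)/(2\gamma\log\gamma)\to1$.
\end{cor}

\begin{proof}
By the Gauss equation, a minimal surface has curvature at most $-c$. By the Gauss--Bonnet theorem, its area is at most $C\gamma$. So the upper bounds follow from Theorem \ref{thm:as}. By Theorem 1.1 of \citet{KM12}, for large $\gamma$ there are at least $(c\gamma)^{2\gamma}$ conjugacy classes of surface subgroups of genus at most $\gamma$. Each gives a different stable surface.
\end{proof}

If $g_0$ is negatively curved, then so is $e^{\sigma u}g_0$ with probability tending to $1$ as $\sigma\to0$.

\subsection{Counting by area}

\begin{cor}\label{cor:area}
For large $A$, the number of stable surfaces of area at most $A$ is at most $e^{CA\log A}$. If $M$ admits a hyperbolic metric, this number is at least $e^{cA\log A}$.
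\end{cor}

\begin{proof}
For the upper bound, take $\gamma=\lceil CA\rceil$ in Theorem \ref{thm:as} and use \eqref{eq:basic}. For the lower bound, a surface subgroup of genus at most $\gamma$ has a minimal representative for the hyperbolic metric, of hyperbolic area at most $4\pi(\gamma-1)$. So its least $g$-area is at most $C\gamma$. Apply the theorem of Kahn and Markovi\'c with $\gamma=\lfloor cA\rfloor$.
\end{proof}

\subsection{Tori}

On every closed three-manifold, there is an open set of metrics with stable tori of unbounded area (\citealp{CM99}). Our bound limits how fast they can accumulate.

\begin{cor}\label{cor:tori}
If $r<\infty$, then $N_g(1,A)\le e^{CA}$ for all $A$. If $M=S\times S^1$ with $S$ a closed orientable hyperbolic surface, then $N_g(1,A)\ge e^{cA}$ for large $A$.
\end{cor}

\begin{proof}
The upper bound is Theorem \ref{thm:as} with $\gamma=1$. The surface $S$ has exponentially many primitive closed geodesics of length at most $cA$. Their products with $S^1$ are tori of $g$-area at most $A$. They are injective on fundamental groups and represent non-conjugate subgroups, so their least-area representatives are distinct.
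\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection{Sharpness}

Corollaries \ref{cor:neg} and \ref{cor:tori} show that neither factor of $e^{CA}\gamma^{2\gamma}$ can be improved, apart from the value of $C$. The factor $\gamma^{2\gamma}$ comes only from the count of triangulations in Lemma \ref{lem:coarse}. For finite $r$, each coarse class contributes at most $e^{CA}$ surfaces on average. We do not know whether the lower bound on $\lambda_1$ is optimal.

\subsection{Regularity and genericity}

We have not tried to minimize the number of derivatives. The loss $\omega$ for $C^\infty$ metrics comes from the Cameron--Martin norm of $h_p$, which varies on the scale $e^{-\kappa A}$. We do not know whether it can be removed. The results concern almost every metric and say nothing about Baire generic metrics. For diffeomorphisms, these two notions lead to very different growth rates (\citealp{Kaloshin00} and \citealp{KH07}).

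\subsection{Unstable surfaces}

Stability gives the curvature estimate, and it places the possible degeneracy at the bottom of the spectrum. There the eigenfunction is positive, and Lemma \ref{lem:det} reduces the problem to one variable. An unstable surface can have small necks, and its Jacobi operator can have a kernel of large dimension. A growth rate for minimal surfaces of positive index would require further ideas, and it remains open.

\end{document}
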